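\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\meas}{\operatorname{meas}}

\title{The Theorems of Bohr--Courant and Bohr--Jessen for Dirichlet Series with Arbitrary Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that in a half-plane where a Dirichlet series has finite order and bounded mean square, its values are dense in $\C$ on every vertical line to the left of its abscissa of boundedness. On such a line the limit distribution is equivalent to Lebesgue measure, and it gives mass $\gg\varepsilon^2$ to the $\varepsilon$-disc about every point, with at most one exception. No arithmetic assumption is made on the coefficients. The frequencies may be the integers or the values of an elliptic polynomial with arbitrary real coefficients. This yields denseness theorems for all Epstein, Barnes and Shintani zeta-functions with real parameters, and for the zeta-function of any set of integers that has a positive density with a power-saving error term.

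\smallskip\noindent MSC 2020: 11M41, 30B50, 11M35, 11E45.
\end{abstract}

\section{Introduction and Statement of the Main Results}

We write $s=\sigma+it$ and consider Dirichlet series
\begin{equation}\label{F}
F(s)=\sum_{n\ge1}a_n\lambda_n^{-s},\qquad a_n\in\C,\quad 0<\lambda_1<\lambda_2<\dots\to\infty,
\end{equation}
which converge absolutely in some half-plane.

Bohr and Courant \cite{BC} showed in 1914 that the curve $t\mapsto\zeta(\sigma+it)$ is dense in $\C$ for $1/2<\sigma\le1$. Bohr and Jessen \cite{BJ}, and then Jessen and Wintner \cite{JW}, refined this by constructing a limit distribution with a density. Voronin's universality theorem \cite{Vo} is the infinite-dimensional form of the same phenomenon. A loosely formulated conjecture of Linnik and Ibragimov predicts that such behaviour is shared by all Dirichlet series with a reasonable analytic continuation; see \cite{St}.

The classical proofs need a sum of independent terms. It comes either from Euler products or from the linear independence of the numbers $\log\lambda_n$; see the survey \cite{Ma}, and \cite{Ba,LSS} for general frequencies. Little is known without such a structure. The best-known test case is the Hurwitz zeta-function $\sum_{n\ge0}(n+\alpha)^{-s}$. Gonek \cite{Go} and Bagchi \cite{Bag} treated rational and transcendental $\alpha$. For algebraic irrational $\alpha$, Sourmelidis and Steuding \cite{SS} proved an effective approximation theorem for the function and its derivatives near $\sigma=1$, and Mine \cite{Mi1,Mi2} reached all of $1/2<\sigma<1$. These results exclude a set of parameters that depends on the target and on the accuracy. Denseness for a given algebraic irrational $\alpha$ is stated as an open problem in \cite{Mi1}.

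We show that the theorems of Bohr--Courant and Bohr--Jessen need no independent terms at all. The only obstruction is the obvious one, that $F$ may be bounded.

Three definitions are needed. Let $\Lambda\subset\R_{>0}$ be the group generated by the $\lambda_n$. We call $(\lambda_n)$ \emph{factorizable} if there are an injective homomorphism $\kappa=(\kappa_1,\kappa_2,\dots):\Lambda\to\bigoplus_{j\ge1}\Z$, an integer $r\ge0$ and a constant $C>0$ such that, for all $n$,
\begin{equation}\label{fact}
\kappa_j(\lambda_n)\ge0\quad(j>r),\qquad
\|\kappa(\lambda_n)\|:=\sum_j|\kappa_j(\lambda_n)|\le C\log(2+\lambda_n).
\end{equation}
Prime factorization shows that $\lambda_n=n$ is factorizable, so the condition is void for ordinary Dirichlet series. Theorem \ref{poly} below verifies it for the values of real polynomials.

We say that $F$ has \emph{bounded mean square for} $\sigma>\sigma_0$ if it continues meromorphically to this half-plane with finitely many poles, has at most polynomial growth as $|t|\to\infty$ in each closed vertical strip of it, and satisfies
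\[
\int_{T_0\le|t|\le T}|F(\sigma+it)|^2\,dt\ll_\sigma T\qquad(\sigma>\sigma_0),
\]
where $T_0$ exceeds the moduli of the poles.

Finally, the \emph{abscissa of boundedness} $\sigma_b$ is the infimum of those $\sigma$ for which $F$ extends holomorphically to $\Re s>\sigma$ and is bounded in each closed vertical strip of that half-plane. For ordinary Dirichlet series it equals the abscissa of uniform convergence, by a theorem of Bohr.

\begin{theorem}\label{main}
Let $F$ be a series \eqref{F} with factorizable frequencies and bounded mean square for $\sigma>\sigma_0$. Fix $\sigma$ with $\sigma_0<\sigma<\sigma_b$. As $T\to\infty$, the distribution of $F(\sigma+it)$ for $t\in[T,2T]$ converges weakly to a probability measure $\mu_\sigma$ with the following properties.
\begin{enumerate}
\item[\rm(i)] For every $a\in\C$, with at most one exception, there is $c>0$ such that
\[
\mu_\sigma\{z:|z-a|<\varepsilon\}\ge c\,\varepsilon^2\qquad(0<\varepsilon\le1).
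\]
\item[\rm(ii)] The measure $\mu_\sigma$ is absolutely continuous, and its density is positive almost everywhere.
\end{enumerate}
In particular, for every $a\in\C$ and every $\varepsilon>0$ the limit
\begin{equation}\label{dense}
\lim_{T\to\infty}\frac1T\meas\{t\in[T,2T]:|F(\sigma+it)-a|<\varepsilon\}
\end{equation}
exists and is positive.
\end{theorem}

On a line $\sigma>\sigma_b$ the function is bounded. So the theorem decides the denseness problem on every line of the half-plane $\sigma>\sigma_0$ other than $\sigma=\sigma_b$. The exception in (i) does occur: for $F=\zeta$ the measure $\mu_\sigma$ has finite negative moments of all orders, so the bound fails at $a=0$.

The closest general result that we know is due to Brevig and Kouroupis \cite{BK}. It says that an ordinary Dirichlet series which is holomorphic and omits two values in a half-plane converges uniformly in every smaller half-plane. Theorem \ref{main} may be read as a statement of this kind in which it suffices that two values are \emph{rarely approached on a single line}.

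Lower bounds for $\sigma_b$ are often immediate. Bohr's inequality \cite{Bo} gives $\sigma_b=1$ for every ordinary Dirichlet series with $|a_n|=1$, and a pole at $s=\gamma$ gives $\sigma_b\ge\gamma$. For non-negative coefficients, all the analytic hypotheses follow from a counting formula.

\begin{theorem}\label{count}
Let $(\lambda_n)$ be factorizable, $a_n\ge0$ and $0\le\beta<\gamma$. Suppose that
\begin{equation}\label{A}
\sum_{\lambda_n\le x}a_n=\sum_\rho x^{\rho}Q_\rho(\log x)+O(x^\beta)\qquad(x\ge1),
\end{equation}
where $\rho$ runs through a finite subset of the strip $\beta<\Re\rho\le\gamma$ containing $\gamma$, the $Q_\rho$ are polynomials, and $Q_\gamma\ne0$. Then the conclusions of Theorem \ref{main} hold for
\[
\frac{\beta+\gamma}2<\sigma<\gamma .
\]
\end{theorem}

Thus, if $\mathcal N$ is any set of positive integers with $cx+O(x^\beta)$ elements up to $x$, where $c>0$, then $\sum_{n\in\mathcal N}n^{-s}$ has dense values on each line $(1+\beta)/2<\sigma<1$. Another example is given by Shintani's series formed with the class numbers of binary cubic forms \cite{Sh}. They satisfy \eqref{A} with $\rho\in\{1,5/6\}$ and $\beta=3/5+\varepsilon$ by \cite{SaSh}, so the theorem applies for $4/5<\sigma<1$.

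Our last result concerns the zeta-functions of polynomials studied by Mellin and Mahler \cite{Mah}.

\begin{theorem}\label{mahler}
Let $\mathcal C$ be $\R^k$ or $[0,\infty)^k$. Let $P\in\R[X_1,\dots,X_k]$ have degree $d\ge1$, and suppose that its homogeneous part of degree $d$ is positive on $\mathcal C\setminus\{0\}$. Then the conclusions of Theorem \ref{main} hold for
\[
Z_P(s)=\sum_{m\in\mathcal C\cap\Z^k,\ P(m)>0}P(m)^{-s}
\qquad\text{and}\qquad \frac{k-1/2}{d}<\sigma<\frac kd .
\]
\end{theorem}

The coefficients of $P$ may be rational, algebraic or transcendental, with any relations among them. The theorem covers the Epstein zeta-function of every positive definite real quadratic form, every Barnes zeta-function with positive periods, and Shintani's zeta-functions of products of linear forms with positive coefficients. For quadratic forms in $k\ge5$ variables, G\"otze's bound \cite{Gz} allows $\beta=k/2-1$ in \eqref{A} and widens the range to $(k-1)/2<\sigma<k/2$. The simplest case, $P=X+\alpha$, gives denseness on all lines $1/2<\sigma<1$ for every Hurwitz zeta-function.

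The proof is topological. We lift $F(\sigma+it)$ to a function on an infinite-dimensional torus, and rotate all coordinates beyond the $J$-th by a common angle. This produces a closed curve in the plane. If a value $a$ is avoided, the winding number of the curve about $a$ cannot change when a single coordinate moves. By the zero-one law it is constant, and for large $J$ the constant is zero. Hence the holomorphic discs bounded by these curves avoid $a$ as well. With two such values, Schottky's theorem forces $F$ to be bounded to the right of the line.

Section 2 collects standard tools. Section 3 contains the argument just described and the factorization of polynomial values. The main results are deduced in Section 4.

\section{Preliminaries}

Let $\T$ be the unit circle, and let $\Omega=\prod_{j\ge1}\T$ carry its Haar probability measure $\PP$. The characters of $\Omega$ are the monomials $\omega^\nu=\prod_j\omega_j^{\nu_j}$ with $\nu\in\bigoplus_j\Z$. For a sequence $u=(u_j)$ of zeros and ones and for $z\in\T$ we put $z^u\omega=(z^{u_j}\omega_j)_j$. This map preserves $\PP$. We write $e_j$ for the $j$-th unit vector.

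\begin{lemma}[Schottky]\label{schottky}
Let $a\ne b$, $M_0>0$ and $0<\theta<1$. There is $M=M(a,b,M_0,\theta)$ such that every holomorphic function $h$ on the unit disc which omits $a$ and $b$ and has $|h(0)|\le M_0$ satisfies $|h(z)|\le M$ for $|z|\le\theta$.
\end{lemma}

\begin{proof}
This is in \cite[Chapter XII, \S3]{Co}.
\end{proof}

\begin{lemma}[Zero-one law]\label{01}
Let $A\subset\Omega$ be measurable and, up to null sets, invariant under $\omega\mapsto z^{e_j}\omega$ for each $j$ and each $z\in\T$. Then $\PP(A)\in\{0,1\}$.
\end{lemma}

\begin{proof}
The $\nu$-th Fourier coefficient of $\mathbf 1_A$ is unchanged when multiplied by $z^{\nu_j}$. It therefore vanishes unless $\nu=0$.
\end{proof}

The passage to the torus goes back to Bohr \cite{Bo}. The next lemma is a limit theorem of the usual kind. We give the proof because we assume no separation of the frequencies.

\begin{lemma}\label{limit}
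Let $F$ have factorizable frequencies and bounded mean square for $\sigma>\sigma_0$. For every $\sigma>\sigma_0$ we have $\sum_n|a_n|^2\lambda_n^{-2\sigma}<\infty$, and the distribution of $F(\sigma+it)$ on $[T,2T]$ converges weakly to the law of
\begin{equation}\label{lift}
f(\omega)=\sum_na_n\lambda_n^{-\sigma}\omega^{\kappa(\lambda_n)}\in L^2(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
For $X\ge1$ let $F_X$ and $f_X$ be the series \eqref{F} and \eqref{lift} with $a_n$ replaced by $a_ne^{-\lambda_n/X}$. They converge absolutely, and for large $c$
\[
F_X(s)=\frac1{2\pi i}\int_{(c)}F(s+w)\Gamma(w)X^w\,dw .
\]
Choose $0<\eta<\min(1,\sigma-\sigma_0)$ so that $F$ has no pole with real part $\sigma-\eta$, and move the contour to $\Re w=-\eta$. The residue at $w=0$ is $F(s)$. For fixed $X$, the residues coming from the poles of $F$ tend to $0$ as $t\to\infty$. Moreover,
\[
\frac1T\int_T^{2T}|F(\sigma-\eta+it+iv)|^2dt\ll1+|v|\qquad(T\ge1,\ v\in\R).
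\]
Minkowski's inequality and the decay of $\Gamma$ now give
\begin{equation}\label{approx}
\limsup_{T\to\infty}\frac1T\int_T^{2T}|F(\sigma+it)-F_X(\sigma+it)|^2dt\ll X^{-2\eta}.
\end{equation}
So the mean square of $F_X$, which equals $\sum_n|a_n|^2\lambda_n^{-2\sigma}e^{-2\lambda_n/X}$, is bounded in $X$. This proves the first assertion, and shows that $f_X\to f$ in $L^2(\Omega)$.

Since $\kappa$ is an injective homomorphism, a product of powers of the $\lambda_n$ equals $1$ exactly when the corresponding monomial in $\omega$ is trivial. Hence the mean value of $F_X^p\overline{F_X^q}$ on the line equals $\int f_X^p\overline{f_X^q}\,d\PP$ for all integers $p,q\ge0$. Both functions are bounded, so the law of $f_X$ is the limit distribution of $F_X(\sigma+it)$. To finish, test against bounded Lipschitz functions and let $X\to\infty$, using \eqref{approx}.
\end{proof}

For a linear main term, the bound in the following lemma is contained in a theorem of Broucke and Hilberdink \cite{BH}. Our proof uses Plancherel's theorem in the manner of Gallagher's lemma.

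\begin{lemma}\label{ms}
If $a_n\ge0$ and \eqref{A} holds, then $F$ has bounded mean square for $\sigma>(\beta+\gamma)/2$, and it has a pole at $s=\gamma$.
\end{lemma}

\begin{proof}
For $x>0$ put
\[
E(x)=\sum_{\lambda_n\le x}a_n-\mathbf 1_{x\ge1}\sum_\rho x^\rho Q_\rho(\log x),
\qquad G(s)=s\int_0^\infty E(x)x^{-s-1}dx .
\]
The function $E$ vanishes near $0$ and is $O(x^\beta)$. So $G$ is holomorphic for $\sigma>\beta$ and is $O(|s|)$ in closed vertical strips there. By partial summation, $F-G$ is a rational function that is bounded at infinity and has a pole at $\gamma$.

For $0<h\le1$ let $E_h(x)=E(xe^h)-E(x)$, so that $E_h(x)\ll x^\beta$. As $a_n\ge0$, the total variation of $E$ on $(0,X]$ is $O(X^{\gamma+\varepsilon})$. Therefore $\int_X^{2X}|E_h(x)|\,dx/x\ll hX^{\gamma+\varepsilon}$. Plancherel's theorem and a dyadic summation give, for $2\sigma>\beta+\gamma$,
\[
\int_{\R}\Bigl|\frac{e^{hs}-1}{s}\,G(s)\Bigr|^2dt=2\pi\int_0^\infty|E_h(x)|^2x^{-2\sigma-1}dx\ll h .
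\]
Take $h=1/(2T)$ with $T$ large. Then $|e^{hs}-1|\ge h|s|/4$ for $|t|\le T$, and we obtain $\int_{-T}^T|G(\sigma+it)|^2dt\ll T$.
\end{proof}

\section{Two Auxiliary Theorems}

Fix $r\ge0$. We consider functions $f=\sum_\nu c_\nu\omega^\nu$ on $\Omega$ such that
\begin{equation}\label{class}
c_\nu=0\ \text{ unless }\nu_j\ge0\text{ for all }j>r,\qquad
\sum_\nu|c_\nu|^2R^{2\|\nu\|}<\infty\ \text{ for some }R>1 .
\end{equation}
For $J\ge r$ let $u_J=(0,\dots,0,1,1,\dots)$ begin with exactly $J$ zeros, and put
\[
f_{J,m}(\omega)=\sum_{\langle\nu,u_J\rangle=m}c_\nu\omega^\nu\qquad(m\ge0).
\]
This is the part of $f$ of degree $m$ in the variables beyond the $J$-th. We call $f$ \emph{tame} if there is $J\ge r$ such that, for every $\theta\in(0,1)$,
\begin{equation}\label{tame}
\|f_{J,m}\|_\infty\le M(\theta)\,\theta^{-m}\qquad(m\ge0)
\end{equation}
with a finite constant $M(\theta)$.

\begin{theorem}\label{torus}
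If $f$ satisfies \eqref{class} and is not tame, then its law has properties {\rm(i)} and {\rm(ii)} of Theorem \ref{main}.
\end{theorem}

\begin{proof}
Let $\mathcal U$ be the countable set consisting of all $e_j$ and all $u_J$ with $J\ge r$. For $u,v\in\mathcal U$ and $z,w\in\T$ define
\[
\Phi_{u,v}(\omega;z,w)=\sum_{m,n\in\Z}\Bigl(\sum_{\langle\nu,u\rangle=m,\ \langle\nu,v\rangle=n}c_\nu\omega^\nu\Bigr)z^mw^n,
\qquad \Phi_u(\omega;z)=\Phi_{u,u}(\omega;z,1).
\]
By \eqref{class}, the inner sum has $L^2$-norm $O(R^{-\max(|m|,|n|)})$. So for almost every $\omega$ the coefficients decay exponentially, and $\Phi_{u,v}(\omega;\cdot)$ is real-analytic on $\T^2$. For fixed $z,w$, a comparison of Fourier coefficients shows that almost surely
\begin{equation}\label{compat}
\Phi_{u,v}(\omega;z,w)=f(z^uw^v\omega),\qquad
\Phi_{u,v}(\omega;\,\cdot\,,w)=\Phi_u(w^v\omega;\,\cdot\,).
\end{equation}
Note also that
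\begin{equation}\label{disc}
\Phi_{u_J}(\omega;z)=\sum_{m\ge0}f_{J,m}(\omega)z^m
\end{equation}
is almost surely holomorphic in a neighbourhood of the closed unit disc.

Call $a\in\C$ \emph{attained} if there are $u,v\in\mathcal U$ such that, with positive probability, $\Phi_{u,v}(\omega;\cdot)$ takes the value $a$ on $\T^2$.

\medskip
\emph{Step 1: the bound in {\rm(i)} holds at every attained value.}
Let $a$ be attained. There are $u,v\in\mathcal U$, a number $L\ge1$ and an event $A$ of positive probability on which $\Phi_{u,v}(\omega;\cdot)$ takes the value $a$ and is $L$-Lipschitz. For $\omega\in A$ and $0<\varepsilon\le1$ we have $|\Phi_{u,v}-a|<\varepsilon$ on an open ball of radius $\varepsilon/L$ in $\T^2$. By \eqref{compat} and Fubini's theorem,
\[
\PP(|f-a|<\varepsilon)=\int_\Omega\meas\{(z,w):|\Phi_{u,v}(\omega;z,w)-a|<\varepsilon\}\,d\PP\gg\PP(A)\,\frac{\varepsilon^2}{L^2},
\]
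where $\T^2$ has total measure $1$.

\medskip
\emph{Step 2: if $a$ is not attained, then for all large $J$ the function \eqref{disc} almost surely omits $a$ on the closed unit disc.}
Since $a$ is not attained, the function \eqref{disc} almost surely omits $a$ on the circle. Let $W_J(\omega)$ be the number of its $a$-points in the disc, counted with multiplicity. This is the winding number of the curve $\Phi_{u_J}(\omega;\cdot)$ about $a$.

Fix $j\ge1$ and $w\in\T$. Almost surely $\Phi_{u_J,e_j}(\omega;\cdot)$ omits $a$ on the whole of $\T^2$. The curves $\Phi_{u_J,e_j}(\omega;\cdot,1)$ and $\Phi_{u_J,e_j}(\omega;\cdot,w)$ are then homotopic in $\C\setminus\{a\}$. In view of \eqref{compat},
\[
W_J(w^{e_j}\omega)=W_J(\omega)\qquad\text{almost surely}.
\]
By Lemma \ref{01}, the probability that $W_J=0$ is either $0$ or $1$.

On the other hand, $\Phi_{u_J}(\omega;1)=f(\omega)$ almost surely, so
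\[
\sup_{|z|\le1}|\Phi_{u_J}(\omega;z)-f(\omega)|\le2\sum_{m\ge1}|f_{J,m}(\omega)| .
\]
The $L^2$-norm of the right-hand side is at most
\[
\frac2{R-1}\Bigl(\sum_{\langle\nu,u_J\rangle\ge1}|c_\nu|^2R^{2\|\nu\|}\Bigr)^{1/2},
\]
which tends to $0$ as $J\to\infty$ because every $\nu$ has finite support. As $a$ is not attained, $f\ne a$ almost surely. It follows that $\PP(W_J=0)\to1$. Hence $\PP(W_J=0)=1$ for all large $J$.

\medskip
\emph{Step 3: at most one value is not attained.}
Suppose that $a\ne b$ are both not attained. By Step 2 there is $J$ for which the function \eqref{disc} almost surely omits $a$ and $b$ in the unit disc. Its value at $z=0$ is $f_{J,0}(\omega)$, which involves only the first $J$ variables. By \eqref{class} and the Cauchy--Schwarz inequality,
\begin{equation}\label{abs}
M_0:=\sum_{\nu\in\Z^J}|c_\nu|\ll\Bigl(\sum_{\nu\in\Z^J}R^{-2\|\nu\|}\Bigr)^{1/2}<\infty .
\end{equation}
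Thus $|f_{J,0}|\le M_0$. Lemma \ref{schottky} bounds \eqref{disc} on $|z|\le\theta$ by a constant $M(\theta)$ that does not depend on $\omega$. Cauchy's inequalities give \eqref{tame}, contrary to the hypothesis. Together with Step 1, this proves (i).

\medskip
\emph{Step 4: proof of {\rm(ii)}.}
Since $\mathcal U$ is countable, a single pair $(u,v)$ accounts for a set of attained values of positive area. By Fubini's theorem, the set $\Phi_{u,v}(\omega;\T^2)$ has positive area with positive probability. For such $\omega$ the Jacobian of $\Phi_{u,v}(\omega;\cdot)$ does not vanish identically.

Put $D_uf=\sum_\nu\langle\nu,u\rangle c_\nu\omega^\nu$. This function again satisfies \eqref{class}, with a smaller $R$. In angular coordinates, the Jacobian at $(z,w)$ is almost surely the value at $z^uw^v\omega$ of
\[
\Delta_{u,v}=\Im\bigl(\overline{D_uf}\,D_vf\bigr).
\]
So $\Delta_{u,v}$ is not almost surely zero. Now $D_uf$ is the sum, in $L^2(\Omega)$, of the functions $D_{e_j}f$ over those $j$ for which the $j$-th entry of $u$ is $1$, and likewise for $v$. By bilinearity, there are $i,j$ such that $\Delta:=\Delta_{e_i,e_j}$ is not almost surely zero.

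Fix $l\ge1$. By \eqref{compat} applied to $D_{e_i}f$ and $D_{e_j}f$, for almost every $\omega$ the function $z\mapsto\Delta(z^{e_l}\omega)$ agrees almost everywhere with a real-analytic function on $\T$. Its zero set is therefore null or of full measure. So the event $\{\Delta=0\}$ satisfies the hypothesis of Lemma \ref{01}, and it must have probability $0$.

Consequently, for almost every $\omega$ the map $\Phi_{e_i,e_j}(\omega;\cdot):\T^2\to\C$ is a local diffeomorphism at almost every point. Under such a map the preimage of a null set is null. By \eqref{compat} and Fubini's theorem, the law of $f$ is absolutely continuous. Its density is positive almost everywhere by (i) and the Lebesgue differentiation theorem.
\end{proof}

The second theorem supplies the factorizations. For $n+\alpha$ with algebraic $\alpha$, the use of prime ideals goes back to Cassels \cite{Ca}, and Mine \cite{Mi1} built a random model from prime ideals and units. We need in addition the size bound in \eqref{fact}, and we allow transcendental coefficients.

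\begin{theorem}\label{poly}
Let $P\in\R[X_1,\dots,X_k]$. Suppose that every $\lambda_n$ equals $P(m)$ for some $m\in\Z^k$ with $\log(2+|m|)\ll\log(2+\lambda_n)$. Then $(\lambda_n)$ is factorizable.
\end{theorem}

\begin{proof}
First let $L$ be a number field and $P_1,\dots,P_h\in L[X_1,\dots,X_k]$. We construct a homomorphism $\kappa':L^\times\to\bigoplus\Z$ whose kernel consists of the roots of unity, such that on the non-zero values $y=P_i(m)$ all coordinates outside a fixed finite set are non-negative and $\|\kappa'(y)\|\ll\log(2+|m|)$.

For these $y$ we have $v_{\mathfrak p}(y)\ge0$ for all prime ideals $\mathfrak p$ outside a fixed finite set. The logarithmic height of $y$ is $O(\log(2+|m|))$, so
\begin{equation}\label{height}
\sum_{\mathfrak p}|v_{\mathfrak p}(y)|+\sum_{\iota:L\to\C}\bigl|\log|\iota(y)|\bigr|\ll\log(2+|m|).
\end{equation}
By Dirichlet's unit theorem there are real linear combinations $\ell_1,\dots,\ell_q$ of the homomorphisms $\log|\iota(\cdot)|$ which together map the unit group onto $\Z^q$, with the roots of unity as kernel. Modulo $1$, each $\ell_j$ is a homomorphism on the group of principal fractional ideals. It extends to all fractional ideals, because $\R/\Z$ is divisible. Hence there are numbers $\vartheta_{j,\mathfrak p}\in[0,1)$ such that
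\[
\varphi_j=\ell_j-\sum_{\mathfrak p}\vartheta_{j,\mathfrak p}\,v_{\mathfrak p}
\]
is integer-valued on $L^\times$. By \eqref{height}, the map $\kappa'=(\varphi_1,\dots,\varphi_q,(v_{\mathfrak p})_{\mathfrak p})$ has the required properties.

Now let $K\subset\R$ be the field generated by the coefficients of $P$. The algebraic closure $K_0$ of $\Q$ in $K$ is a number field. The group $\Lambda\subset K^\times$ contains no root of unity other than $1$. If $K=K_0$, we are done.

Otherwise $K$ is the function field of a normal projective variety $V$ over $K_0$, of dimension $g\ge1$. The divisor map $\operatorname{div}:K^\times\to\operatorname{Div}(V)$ has kernel $K_0^\times$, and $\operatorname{Div}(V)$ is free on the countable set of prime divisors. Let $D$ be an effective divisor that bounds the poles of all coefficients of $P$. If $P(m)\ne0$, then $\operatorname{div}P(m)+D$ is effective and has the same degree as $D$ in a fixed projective embedding. So the coordinates of $\operatorname{div}P(m)$ are non-negative outside the support of $D$, and $\|\operatorname{div}P(m)\|\le2\deg D$.

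Choose a smooth closed point of $V$ at which all coefficients of $P$ are regular. Its residue field $L$ is a number field, and its completed local ring is isomorphic to $L[[t_1,\dots,t_g]]$. Assign to a non-zero power series the coefficient of its lexicographically least monomial. This assignment is multiplicative, so it defines a homomorphism $\operatorname{lc}:K^\times\to L^\times$. On $K_0^\times$ it is the residue map, which is injective. The coefficients of $P$ span a finite-dimensional $L$-subspace of $L[[t_1,\dots,t_g]]$, and only finitely many least monomials occur in such a subspace. Hence there are $P_1,\dots,P_h\in L[X_1,\dots,X_k]$ such that $\operatorname{lc}P(m)$ is always one of the numbers $P_i(m)$.

Take $\kappa'$ for these polynomials and put $\kappa=(\kappa'\circ\operatorname{lc},\operatorname{div})$. Its kernel consists of roots of unity, so it is injective on $\Lambda$. After the coordinates are renumbered, it satisfies \eqref{fact}.
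\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{count} and \ref{mahler}}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{limit}, the measure $\mu_\sigma$ exists and is the law of the function $f$ in \eqref{lift}. Choose $R>1$ with $C\log R<\sigma-\sigma_0$. Then $R^{\|\kappa(\lambda_n)\|}\ll\lambda_n^{C\log R}$, and the first assertion of Lemma \ref{limit}, applied at $\sigma-C\log R$, shows that $f$ satisfies \eqref{class}. By Theorem \ref{torus}, properties (i) and (ii) follow once we show that $f$ is not tame.

Suppose that \eqref{tame} holds for some $J$. For $H>J$ let $F^H$ be the subseries of \eqref{F} over those $n$ for which $\kappa_j(\lambda_n)=0$ for all $j>H$. As in \eqref{abs}, it converges absolutely for $\Re s\ge\sigma$. Write $F^H=\sum_{m\ge0}F_m^H$, where $F_m^H$ contains the terms with $\langle\kappa(\lambda_n),u_J\rangle=m$.

The lift of $F^H_m$ to $\Omega$ is the conditional expectation of $f_{J,m}$ given the first $H$ coordinates. It is continuous, so it is bounded everywhere by $M(\theta)\theta^{-m}$. For real $t$, the character $\kappa(\lambda)\mapsto\lambda^{-it}$ of $\kappa(\Lambda)$ extends to $\bigoplus\Z$, and is therefore given by a point of $\Omega$. It follows that
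\[
|F_m^H(\sigma+it)|\le M(\theta)\theta^{-m}\qquad(t\in\R).
\]
By \eqref{fact}, every frequency in $F^H_m$ is at least $c_1e^{m/C}$, where $c_1=\lambda_1/(2+\lambda_1)$. So $(c_1e^{m/C})^{s-\sigma}F_m^H(s)$ is bounded and continuous in $\Re s\ge\sigma$, and holomorphic in the interior. The Phragm\'en--Lindel\"of principle gives
\[
|F_m^H(s)|\le M(\theta)\,\theta^{-m}\bigl(c_1e^{m/C}\bigr)^{\sigma-\Re s}\qquad(\Re s\ge\sigma).
\]
Given $0<\eta<B$, take $\theta=e^{-\eta/(2C)}$ and sum over $m$. We find that
\[
|F^H(s)|\le M(\theta)\,c_1^{-B}\sum_{m\ge0}e^{-\eta m/(2C)}\qquad(\sigma+\eta\le\Re s\le\sigma+B),
\]
uniformly in $H$. As $H\to\infty$, we have $F^H\to F$ in the half-plane of absolute convergence. By Vitali's theorem, $F$ extends holomorphically to $\Re s>\sigma$ and is bounded in each closed vertical strip there. This contradicts $\sigma<\sigma_b$.

Thus (i) and (ii) hold. By (ii), every disc has positive $\mu_\sigma$-measure and its boundary has measure zero. Weak convergence now gives the assertion about \eqref{dense}.
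\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
The series converges absolutely for $\sigma>\gamma$. By Lemma \ref{ms}, Theorem \ref{main} applies with $\sigma_0=(\beta+\gamma)/2$ and $\sigma_b=\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mahler}]
Let $P_d$ be the homogeneous part of $P$ of degree $d$. For large $y\in\mathcal C$ we have $P(y)\asymp|y|^d$ and $P(y)^{1/d}=P_d(y)^{1/d}+O(1)$. Let $\lambda_n$ run through the distinct positive values of $P$ on $\mathcal C\cap\Z^k$, and let $a_n$ be their multiplicities. By Theorem \ref{poly}, the sequence $(\lambda_n)$ is factorizable.

For large $x$, the region $\{y\in\mathcal C:P(y)\le x\}$ lies between two dilates, by factors $x^{1/d}+O(1)$, of the compact semialgebraic set $\mathcal B=\{y\in\mathcal C:P_d(y)\le1\}$. Davenport's lemma \cite{Da} gives $\operatorname{vol}(\mathcal B)Y^k+O(Y^{k-1})$ lattice points in $Y\mathcal B$ for $Y\ge1$. Hence
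\[
\sum_{\lambda_n\le x}a_n=\operatorname{vol}(\mathcal B)\,x^{k/d}+O\bigl(x^{(k-1)/d}\bigr),
\]
and Theorem \ref{count} applies with $\gamma=k/d$ and $\beta=(k-1)/d$.
\end{proof}

\section{Concluding Remarks}

Schottky's theorem has long been used in the value-distribution of Dirichlet series, through discs in the $s$-plane; see \cite[Chapter XI]{Ti} and \cite{BK}. Such discs cannot confine the conclusion to a prescribed line. The discs \eqref{disc} have their whole boundary on the torus that models this line. In finitely many variables, the link between winding numbers on the torus and zeros in the polydisc is classical \cite{Ru}. In our setting the lifted function is unbounded and only measurable, and the zero-one law takes the place of connectedness.

Our argument never constructs an approximating point, and this is why the multiplicative relations among the frequencies play no role. It also has limits. Unlike the results of \cite{SS}, ours give no bound for the first $t$ counted in \eqref{dense}. They say nothing about the lines $\sigma=\sigma_0$ and $\sigma=\sigma_b$, and so nothing about the critical line of $\zeta(s)$.

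Finally, both the winding number and Schottky's theorem concern a single complex value. We have therefore established the one-dimensional form of the Linnik--Ibragimov conjecture, and we do not claim universality or joint denseness with derivatives. It would be interesting to know which further hypotheses these require, and in particular whether they hold for all the zeta-functions of Theorem \ref{mahler}.

\end{document}
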